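\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{notation}[equation]{Notation}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\coh}{coh}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\shHom}{\mathcal{H}\!\mathit{om}}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\R}{\mathbf R}
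\newcommand{\Lder}{\mathbf L}
\newcommand{\sA}{\mathcal A}
\newcommand{\sB}{\mathcal B}
\newcommand{\sC}{\mathcal C}
\newcommand{\sF}{\mathcal F}
\newcommand{\sG}{\mathcal G}
\newcommand{\sH}{\mathcal H}
\newcommand{\sK}{\mathcal K}
\newcommand{\sM}{\mathcal M}
\newcommand{\sN}{\mathcal N}
\newcommand{\sO}{\mathcal O}
\newcommand{\sP}{\mathcal P}
\newcommand{\sQ}{\mathcal Q}
\newcommand{\sT}{\mathcal T}
\newcommand{\ssm}{\smallsetminus}
\newcommand{\dto}{\dashrightarrow}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\setlist[enumerate]{label={\normalfont(\arabic*)},topsep=0pt,itemsep=0pt,leftmargin=*}

\title{Fourier--Mukai Kernels of Crepant Birational Maps of Threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\phi: X \dto Y$ be a crepant birational map of smooth projective threefolds, such as any birational map of Calabi--Yau threefolds. It is known that $X$ and $Y$ are derived equivalent, but the equivalence is built from a chain of flops. We describe a kernel directly in terms of $\phi$. There is a smallest partial normalisation $W$ of the graph of $\phi$ whose structure sheaf has no higher direct images on $X$. We show that $W$ is Cohen--Macaulay and that pulling back to $W$ and pushing forward to $Y$ is an equivalence. We also lift every relation between flops to a relation between flop functors, and prove a categorical Gromov--Yomdin theorem for crepant birational automorphisms.
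\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{INTRO}

Throughout, a \emph{threefold} is a smooth connected complex projective variety of dimension three, and $D(X)$ is the bounded derived category of coherent sheaves on $X$. Let
\[ \phi: X \dto Y \]
be a birational map of threefolds which is \emph{crepant}: that is, $\omega_X$ and $\omega_Y$ have isomorphic pullbacks to a resolution of $\phi$. Such a map is also called a $K$-equivalence. If $\omega_X$ and $\omega_Y$ are nef, and in particular if $X$ and $Y$ are Calabi--Yau, then every birational map between them is crepant. Let $\Gamma \subseteq X \times Y$ be the closure of the graph of $\phi$, with its reduced structure, and let $p$ and $q$ be the projections to $X$ and $Y$.

In this paper we construct from $\Gamma$ a variety $W$ for which $\R q_* \Lder p^*: D(X) \to D(Y)$ is an equivalence. This solves, for smooth threefolds, the problem of attaching a geometric Fourier--Mukai kernel to a $K$-equivalence.

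We first recall what is known. Bondal and Orlov \cite{BO} showed that the common blowup of the two sides of an Atiyah flop induces a derived equivalence. Bridgeland constructed an equivalence for every threefold flop, and Chen identified its kernel.

\begin{theorem}\label{ithm:flop}
{\rm (\cite{Bri,Chen})}
If $X \to Z \leftarrow X^+$ is a flop of threefolds, then the structure sheaf of $X \times_Z X^+$ is the kernel of an equivalence $D(X) \to D(X^+)$.
\end{theorem}

The general case is reduced to this one by a theorem of Kawamata, which for minimal models goes back to \cite{Kol}.

\begin{theorem}\label{ithm:chain}
{\rm (\cite[Theorem~4.6]{Kaw})}
Every crepant birational map of threefolds is a composition of flops and isomorphisms.
\end{theorem}

Thus $D(X) \simeq D(Y)$. However, the equivalence obtained in this way depends on the chain of flops, and its kernel is an iterated convolution. This kernel need not be a sheaf and need not be supported on $\Gamma$: flopping a $(-1,-1)$-curve back and forth produces powers of a spherical twist. Nor does the formula in Theorem~\ref{ithm:flop} extend, since $X$ and $Y$ usually have no common small contraction over which to form a fibre product.

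Our replacement for the fibre product is a \emph{partial normalisation} of $\Gamma$, meaning a variety $W$ with a finite birational morphism to $\Gamma$. We compare partial normalisations by inclusion of their structure sheaves in the function field $\CC(\Gamma)$, and we continue to write $p$ and $q$ for the maps from $W$ to $X$ and $Y$. We show:

\begin{theorem}\label{ithm:main1}
{\rm (Theorem~\ref{thm:W})}
Let $\phi: X \dto Y$ be a crepant birational map of threefolds. Among the partial normalisations of $\Gamma$ with $R^1p_*\sO_W = 0$ there is a smallest one, $W$. Further:
\begin{enumerate}
\item $W$ is Cohen--Macaulay;
\item the same variety is obtained if the roles of $X$ and $Y$ are exchanged;
\item the functor $\R q_* \Lder p^*: D(X) \to D(Y)$ defined by $W$ is an equivalence; and
\item $W$ is the smallest partial normalisation of $\Gamma$ for which {\rm (3)} holds.
\end{enumerate}
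\end{theorem}

The variety $W$ need not be normal, and it differs from $\Gamma$ as soon as a fibre of $\Gamma$ contains a cycle of curves; see Section~\ref{EXAMPLES}. The restriction on the dimension is necessary. The graph of a Mukai flop of fourfolds is smooth, and Kawamata \cite{Kaw} and Namikawa \cite{Nam} showed that it does not induce an equivalence.

Flops do not appear in the statement of Theorem~\ref{ithm:main1}, but the proof uses them. Each flop has two natural equivalences, namely the functor of Theorem~\ref{ithm:flop} and the inverse of the functor for the opposite flop. Fix a total order $<$ on the lattice $N_1(X)$ of curve classes, and at each step of a chain of flops let the sign of the flopped curves decide between the two. Call the composite $\Phi_{\phi,<}$.

\begin{theorem}\label{ithm:main2}
{\rm (Theorem~\ref{thm:functor})}
The equivalence $\Phi_{\phi,<}$ does not depend on the chain of flops. Its kernel is a Cohen--Macaulay sheaf of rank one on $\Gamma$, and its formation is compatible with composition of birational maps.
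\end{theorem}

In particular, any group of crepant birational automorphisms of $X$ which preserves a total order on $N_1(X)$ embeds in $\Aut D(X)$.

Our last main theorem is an application to dynamics. Dimitrov, Haiden, Katzarkov and Kontsevich \cite{DHKK} defined the entropy $h(\Psi)$ of an autoequivalence $\Psi$, and in their closing section they suggest comparing it with the dynamical degrees of birational maps. For an automorphism, Kikuta and Takahashi \cite{KT} proved that $h$ is the logarithm of the largest dynamical degree, as in the Gromov--Yomdin theorem. For general autoequivalences of Calabi--Yau varieties, the entropy can exceed the logarithm of the spectral radius on cohomology \cite{Fan}.

\begin{theorem}\label{ithm:main3}
{\rm (Theorem~\ref{thm:entropy})}
Let $\phi$ be a crepant birational automorphism of a threefold, with largest dynamical degree $\lambda(\phi)$. For any order $<$,
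\[ \lim_{n \to \infty} \tfrac{1}{n}\, h(\Phi_{\phi^n,<}) = \log \lambda(\phi). \]
If $\phi$ preserves $<$, then $h(\Phi_{\phi,<}) = \log \lambda(\phi)$.
\end{theorem}

The earlier work closest to ours is that of Toda \cite{Toda}. He showed that slope stability for one-dimensional sheaves on a Calabi--Yau threefold continues across the walls given by flops. The invariant category of Section~\ref{CATEGORY} is a limiting form of the hearts of his stability conditions, and the idea that such a category should survive a flop comes from there. Donovan and Wemyss \cite{DW} proved braid relations between flop functors, and Hirano and Wemyss \cite{HW} showed that there are no others. Their results concern flops over a single small contraction, whereas Theorem~\ref{ithm:main2} applies to arbitrary chains. The method of showing that a complex is a sheaf by comparing its homological dimension with the codimension of its support is taken from Bridgeland and Maciocia \cite{BM}.
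\medskip

\noindent{\bf Organisation of the paper.}
Section~\ref{PRELIM} fixes notation and states the results on flops that we use. In Section~\ref{CATEGORY} we attach to an order on $N_1(X)$ a category of two-term complexes, and prove that it is preserved by flops. We deduce Theorem~\ref{ithm:main2} in Section~\ref{SHEAF}. In Section~\ref{VARIETY} we identify the kernel for one choice of order, which gives Theorem~\ref{ithm:main1}. Finally, Section~\ref{ENTROPY} computes entropy.

\section{Preliminaries}\label{PRELIM}

\subsection{Conventions}
Points are closed points, and $\sO_x$ is the skyscraper sheaf at $x$. We write $\sH^i(E)$ for the cohomology sheaves of a complex $E$. An object $\sK \in D(X \times Y)$ is the kernel of the functor
\[ \Phi_\sK = \R q_*(\sK \otimes^{\Lder} p^*(-)): D(X) \to D(Y). \]
The derived restriction of $\sK$ to $\{x\} \times Y$ is $\Phi_\sK(\sO_x)$. If $\Phi_\sK$ is an equivalence between threefolds, then by \cite[Proposition~5.9]{Huy} its inverse has kernel
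\begin{equation}\label{dagger}
\sK^\dagger = \R\!\shHom_{X \times Y}(\sK, q^*\omega_Y)[3].
\end{equation}
The same formula gives the inverse of an equivalence $D(Y) \to D(X)$ with kernel $\sK$. Note that $\sK^{\dagger\dagger} \cong \sK$, and that $\sK$ and $\sK^\dagger$ have the same support.

Let $\coh_1 X$ be the category of coherent sheaves with support of dimension at most one, and let $D_1(X) \subseteq D(X)$ consist of the complexes with cohomology in $\coh_1 X$. Let $N^1(X)$ be the lattice of divisors modulo numerical equivalence, and let $N_1(X)$ be the dual lattice. An object $F \in D_1(X)$ has a curve class $[F] \in N_1(X)$, and we set
\[ \cl(F) = (\chi(F), [F]) \in \ZZ \oplus N_1(X). \]
This is additive on triangles. For a line bundle $L$ we have
\begin{equation}\label{RR}
\chi(F \otimes L) = \chi(F) + L \cdot [F].
\end{equation}

\subsection{Crepant maps and their lifts}\label{LIFTS}
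A crepant birational map $\phi: X \dto Y$ is an isomorphism in codimension one. We may therefore choose closed subsets $B \subseteq X$ and $B' \subseteq Y$ of dimension at most one so that $\phi$ restricts to an isomorphism $X \ssm B \to Y \ssm B'$. We enlarge $B$ and $B'$ whenever it is convenient. Inside $\Gamma$ we have
\[ p^{-1}(B) = q^{-1}(B') = \Gamma \cap (B \times B'). \]
Hence the fibres of $\Gamma$ over $X$ and over $Y$ have dimension at most one, and $R^1p_*$ and $R^1q_*$ are right exact on $\coh \Gamma$. Strict transform gives an isomorphism $N^1(X) \to N^1(Y)$, and so an isomorphism $N_1(X) \to N_1(Y)$ compatible with the pairing. We denote both by $\phi_*$.

\begin{defn}
A \emph{lift} of $\phi$ is an equivalence $\Phi = \Phi_\sK: D(X) \to D(Y)$ such that $\Phi(\sO_X) \cong \sO_Y$, and $\Phi(\sO_x) \cong \sO_{\phi(x)}$ for all $x$ outside a closed subset of dimension at most one.
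\end{defn}

Composites and inverses of lifts are again lifts.

\begin{lemma}\label{lem:lift}
Let $\Phi = \Phi_\sK$ be a lift of $\phi$. Then, for suitable $B$ and $B'$:
\begin{enumerate}
\item $\sK \cong \sO_\Gamma$ on the complement of $B \times B'$;
\item $\Phi$ preserves ranks, acts on first Chern classes by $\phi_*$, and takes $D_1(X)$ onto $D_1(Y)$; and
\item $\cl(\Phi F) = (\chi(F), \phi_*[F])$ for all $F \in D_1(X)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) For $x \notin B$, the derived restriction of $\sK$ to $\{x\} \times Y$ is $\sO_{\phi(x)}$. By \cite[Lemma~3.31]{Huy}, the restriction of $\sK$ to $(X \ssm B) \times Y$ is a sheaf which is flat over $X \ssm B$. Its fibres have length one, so it is a line bundle on the graph. The same argument applies to $\sK^\dagger$ on $X \times (Y \ssm B')$. These two open sets cover the complement of $B \times B'$, and the line bundle is trivial because $\Phi(\sO_X) \cong \sO_Y$.

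(2) By (1), the restriction of $\Phi E$ to $Y \ssm B'$ is identified by $\phi$ with the restriction of $E$ to $X \ssm B$. All three claims follow.

(3) For a line bundle $L$ on $X$ we have $\chi(F \otimes L) = \chi(L^{-1}, F) = \chi(\Phi(L^{-1}), \Phi F)$. The object $\Phi(L^{-1})$ has rank one and first Chern class $-\phi_*L$. By Riemann--Roch, the last term is therefore $\chi(\Phi F) + \phi_*L \cdot [\Phi F]$. Now compare with \eqref{RR}.
\end{proof}

\subsection{Flops}\label{FLOPS}
A \emph{flop} is a diagram $X \xrightarrow{f} Z \xleftarrow{f^+} X^+$ of small crepant contractions of relative Picard number one onto a normal projective variety, such that the strict transform of an $f$-ample divisor is $f^+$-antiample. If $X$ is smooth then so is $X^+$ \cite{Kol}. The classes of the curves contracted by $f$ lie on one ray in $N_1(X)$, and $\phi_*$ takes this ray to the negative of the corresponding ray for $f^+$.

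We recall the perverse coherent sheaves of \cite{Bri}, in the form given in \cite[Section~3.1]{VdB}. Let $\sC$ be the category of coherent sheaves $C$ on $X$ with $\R f_* C = 0$. Then
\[
\sF_{-1} = \{ F \in \coh X \mid f_*F = 0 \}, \qquad \sF_0 = \{ F \in \sF_{-1} \mid \Hom(\sC, F) = 0 \}
\]
are the torsion-free classes of torsion pairs $(\sT_i, \sF_i)$ in $\coh X$. For $i \in \{-1,0\}$, the category ${}^i\!\Per(X/Z)$ is the corresponding tilt. It consists of the complexes $E$ with $\sH^{-1}(E) \in \sF_i$, with $\sH^0(E) \in \sT_i$, and with no other cohomology.

\begin{theorem}\label{thm:bridgeland}
{\rm (\cite[Theorem~1.1 and Section~4]{Bri}; see also \cite[Theorem~4.4.2]{VdB})}
A flop $X \dto X^+$ of threefolds has a lift $\mathsf F: D(X) \to D(X^+)$ which takes ${}^0\!\Per(X/Z)$ onto ${}^{-1}\!\Per(X^+/Z)$.
\end{theorem}

This is the functor of Theorem~\ref{ithm:flop}, although we will not need its kernel. We write $\mathsf F^+: D(X^+) \to D(X)$ for the functor attached to the opposite flop.

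\section{A flop-invariant category}\label{CATEGORY}

A single flop functor moves a skyscraper sheaf into two cohomological degrees, so one might expect a chain of $r$ flops to spread it over $r+1$ degrees. In this section we show that two degrees suffice for any chain, provided that the functors are chosen consistently.

\subsection{The category of interest}
An \emph{order} on $X$ is a total order $<$ on the group $N_1(X)$ which is compatible with addition. We extend it lexicographically to $\ZZ \oplus N_1(X)$, so that $(m,\beta) > 0$ if $m > 0$, or if $m = 0$ and $\beta > 0$. A crepant birational map $\phi: X \dto Y$ carries $<$ to an order on $Y$, which we denote by $\phi_*{<}$.

\begin{defn}\label{def:P}
Fix an order on $X$. Let $\sB$ be the heart of a bounded t-structure on $D_1(X)$, with cohomology functors $\sH^i_\sB$. Define $\sP(\sB)$ to be the full subcategory of objects $E \in D_1(X)$ such that:
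\begin{enumerate}[label={\normalfont(\alph*)}]
\item $\sH^i_\sB(E) = 0$ for $i > 0$, and every quotient $Q$ of $\sH^0_\sB(E)$ in $\sB$ has $\cl(Q) \geq 0$;
\item $\sH^i_\sB(E) = 0$ for $i < -1$, and every subobject $S$ of $\sH^{-1}_\sB(E)$ in $\sB$ has $\cl(S) \leq 0$.
\end{enumerate}
We set $\sP(X,<) = \sP(\coh_1 X)$.
\end{defn}

Since $\cl(\sO_x) = (1,0) > 0$, every skyscraper sheaf lies in $\sP(X,<)$. For the same reason, if $E \in \sP(X,<)$ then $\sH^{-1}(E)$ has no nonzero subsheaf of finite length.

The next lemma lets us compute $\sP(X,<)$ using other hearts.

\begin{lemma}\label{lem:tilt}
Let $(\sT,\sF)$ be a torsion pair in $\sA = \coh_1 X$, with tilt $\sB$. If $\cl(F) < 0$ for all nonzero $F \in \sF$, then $\sP(\sB) = \sP(\sA)$.
\end{lemma}
\begin{proof}
For $G \in \sA$, let $G_t \in \sT$ be its torsion subobject and let $G_f = G/G_t \in \sF$. For any $E \in D_1(X)$ there are exact sequences in $\sB$
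\begin{equation}\label{twohearts}
0 \to \sH^{i-1}(E)_f[1] \to \sH^i_\sB(E) \to \sH^i(E)_t \to 0.
\end{equation}
Recall also that a short exact sequence in $\sA$ with all its terms in $\sT$ is exact in $\sB$. We treat conditions (a) and (b) separately.

Suppose that (a) holds for $\sA$. Then $\sH^0(E)_f$ has $\cl \geq 0$, so it is zero. By \eqref{twohearts}, $\sH^i_\sB(E) = 0$ for $i > 0$. Let $Q$ be a quotient of $\sH^0_\sB(E)$ in $\sB$. Then $\sH^0(Q)$ is a quotient of $\sH^0(E)$ in $\sA$, and $\sH^{-1}(Q) \in \sF$. Thus
\[ \cl(Q) = \cl(\sH^0(Q)) - \cl(\sH^{-1}(Q)) \geq 0. \]

Conversely, suppose that (a) holds for $\sB$. By \eqref{twohearts}, $\sH^i(E) = 0$ for $i > 0$, and $G = \sH^0(E)$ lies in $\sT$ and is a quotient of $\sH^0_\sB(E)$ in $\sB$. If $N$ is a subsheaf of $G$, then $G/N_t$ is a quotient of $G$ in $\sB$. Thus
\[ \cl(G/N) = \cl(G/N_t) - \cl(N_f) \geq 0. \]

Now suppose that (b) holds for $\sA$, and let $G = \sH^{-1}(E)$. By \eqref{twohearts}, $\sH^i_\sB(E) = 0$ for $i < -1$, and $\sH^{-1}_\sB(E) = G_t$. Let $S$ be a subobject of $G_t$ in $\sB$, with quotient $Q$. The long exact sequence of cohomology sheaves shows that $S$ is a sheaf, and that the map of sheaves $S \to G_t$ has kernel $\sH^{-1}(Q) \in \sF$. Its image is a subsheaf of $G$. Both the kernel and the image have $\cl \leq 0$, so $\cl(S) \leq 0$.

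Finally, suppose that (b) holds for $\sB$. The subobject $\sH^{-2}(E)_f[1]$ of $\sH^{-1}_\sB(E)$ would have $\cl > 0$ if it were nonzero, so it vanishes. With \eqref{twohearts}, this gives $\sH^i(E) = 0$ for $i < -1$, and $\sH^{-1}_\sB(E) = G_t$ where $G = \sH^{-1}(E)$. If $S$ is a subsheaf of $G$, then $S_t$ is a subobject of $G_t$ in $\sB$. Thus $\cl(S) = \cl(S_t) + \cl(S_f) \leq 0$.
\end{proof}

\subsection{Invariance under flops}
Let $\phi: X \dto X^+$ be a flop and let $<$ be an order on $X$. The classes of the curves contracted by $f$ are either all positive or all negative. We say that the lift of $\phi$ \emph{selected} by $<$ is $\mathsf F$ in the first case and $(\mathsf F^+)^{-1}$ in the second.

\begin{proposition}\label{prop:invariance}
The lift selected by $<$ takes $\sP(X,<)$ onto $\sP(X^+, \phi_*{<})$.
\end{proposition}
\begin{proof}
The curves contracted by $f$ and those contracted by $f^+$ have opposite signs. After exchanging $X$ and $X^+$ if necessary, we may assume that the former are positive and the latter negative. The selected lift is then $\mathsf F$.

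A nonzero sheaf $F$ with $f_*F = 0$ is one-dimensional and is supported on the contracted curves. It has $\chi(F) = -h^0(R^1f_*F) \leq 0$, with equality only if $F \in \sC$. Hence the nonzero objects of $\sF_0$ on $X$ have $\chi < 0$. Likewise, the nonzero objects of $\sF_{-1}$ on $X^+$ have $\chi \leq 0$ and negative curve class. In both cases $\cl < 0$.

The torsion pairs of Section~\ref{FLOPS} restrict to the Serre subcategories $\coh_1 X$ and $\coh_1 X^+$. Their tilts are
\[ \sB = {}^0\!\Per(X/Z) \cap D_1(X), \qquad \sB^+ = {}^{-1}\!\Per(X^+/Z) \cap D_1(X^+). \]
By Lemma~\ref{lem:tilt}, $\sP(\sB) = \sP(X,<)$ and $\sP(\sB^+) = \sP(X^+,\phi_*{<})$. By Theorem~\ref{thm:bridgeland} and Lemma~\ref{lem:lift}, the functor $\mathsf F$ takes $\sB$ onto $\sB^+$ and preserves the sign of $\cl$. It therefore takes $\sP(\sB)$ onto $\sP(\sB^+)$.
\end{proof}

\section{The kernel: the sheaf}\label{SHEAF}

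We now turn the bound on the images of points into a statement about kernels. We need the acyclicity lemma of Peskine and Szpiro, in the following form.

\begin{lemma}\label{lem:PS}
{\rm (\cite[Lemme~I.1.8]{PS})}
Let $R$ be a Cohen--Macaulay local ring of dimension at least $s$, and let $F$ be a complex of finitely generated free $R$-modules in degrees $-s, \dots, 0$. If $H^i(F)$ has finite length for all $i < 0$, then $H^i(F) = 0$ for all $i < 0$.
\end{lemma}

\begin{proposition}\label{prop:CM}
Let $\Phi_\sK$ be a lift of $\phi: X \dto Y$. Suppose that there is an order $<$ on $Y$ such that $\Phi_\sK(\sO_x) \in \sP(Y,<)$ for all $x \in X$. Then $\sK$ is a Cohen--Macaulay, torsion-free $\sO_\Gamma$-module of rank one. Further, $\R p_*\sK \cong \sO_X$ and $\R q_*\sK \cong \sO_Y$.
\end{proposition}
\begin{proof}
Let $F_x = \Phi_\sK(\sO_x)$. The stalks of $\sH^0(F_x)$ have projective dimension at most $3$. The sheaf $\sH^{-1}(F_x)$ has no nonzero subsheaf of finite length, so its stalks have projective dimension at most $2$. There is no other cohomology, and so the derived fibre of $F_x$ at any $y \in Y$ lies in degrees $-3, \dots, 0$. This is also the derived fibre of $\sK$ at $(x,y)$. Thus $\sK$ is locally a complex of free modules in degrees $-3, \dots, 0$.

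By Lemma~\ref{lem:lift}(1), $\sK$ is supported on $\Gamma \cup (B \times B')$, which has codimension $3$ in $X \times Y$. If $\bigoplus_{i<0}\sH^i(\sK)$ were nonzero, then localising at a generic point of its support would contradict Lemma~\ref{lem:PS}. So $\sK$ is a sheaf. It has projective dimension at most $3$ and support of codimension at least $3$, so it is Cohen--Macaulay of pure dimension $3$ by the Auslander--Buchsbaum formula.

As $\dim B \times B' \leq 2$, the only associated point of $\sK$ is the generic point of $\Gamma$, and there $\sK$ agrees with $\sO_\Gamma$. It follows that $\sK$ is annihilated by the ideal of $\Gamma$, and is torsion-free of rank one on $\Gamma$.

We have $\R q_*\sK = \Phi_\sK(\sO_X) \cong \sO_Y$. The derived fibre of $\R p_*\sK$ at $x$ is
\[ \R\!\Hom_Y(\sO_Y, F_x) \cong \R\!\Hom_X(\sO_X, \sO_x) = \CC, \]
so $\R p_*\sK$ is a line bundle. It is trivial on $X \ssm B$, and hence on $X$.
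\end{proof}

We can now prove Theorem~\ref{ithm:main2}.

\begin{theorem}\label{thm:functor}
Let $\phi: X \dto Y$ be a crepant birational map of threefolds, and let $<$ be an order on $X$.
\begin{enumerate}
\item Up to isomorphism, there is a unique lift $\Phi_{\phi,<}$ of $\phi$ which takes $\sP(X,<)$ onto $\sP(Y,\phi_*{<})$.
\item For any factorisation of $\phi$ into flops and isomorphisms, $\Phi_{\phi,<}$ is the composite of the selected lifts of the flops and the pushforwards along the isomorphisms.
\item The kernel of $\Phi_{\phi,<}$ is a Cohen--Macaulay, torsion-free $\sO_\Gamma$-module of rank one.
\item If $\psi: Y \dto Y'$ is crepant, then $\Phi_{\psi\phi,<} \cong \Phi_{\psi,\phi_*<} \circ \Phi_{\phi,<}$.
\end{enumerate}
\end{theorem}
\begin{proof}
A factorisation exists by Theorem~\ref{ithm:chain}. Carry the order along it. By Proposition~\ref{prop:invariance}, the composite described in (2) has the property in (1).

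Suppose that $\Phi$ and $\Phi'$ both have this property. Then $\Phi^{-1}\Phi'$ is a lift of the identity which preserves $\sP(X,<)$. By Proposition~\ref{prop:CM}, its kernel is a sheaf on the diagonal whose pushforward to $X$ is $\sO_X$. The kernel is therefore the structure sheaf of the diagonal, and $\Phi \cong \Phi'$. This proves (1) and (2). Part (3) is Proposition~\ref{prop:CM}, and (4) follows from uniqueness.
\end{proof}

\begin{corollary}\label{cor:group}
Let $\Pi$ be a group of crepant birational automorphisms of $X$ which preserves an order $<$. Then $\phi \mapsto \Phi_{\phi,<}$ is an injective homomorphism from $\Pi$ to the group $\Aut D(X)$ of isomorphism classes of autoequivalences. \qed
\end{corollary}

\section{The kernel: the variety}\label{VARIETY}

For a suitable order, the kernel in Theorem~\ref{thm:functor} is as small as possible. We will use this to show that it is a sheaf of algebras, and to describe it without reference to flops.

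\subsection{A minimality property}

\begin{notation}\label{not:K}
Fix a crepant birational map $\phi: X \dto Y$. Choose an order on $Y$ for which all nonzero effective curve classes are negative. For example, take a lexicographic order whose first coordinate is $\beta \mapsto -H \cdot \beta$, where $H$ is ample. Let $<$ be the corresponding order on $X$, and let $\sK_0$ be the kernel of $\Phi_{\phi,<}$.

We say that a coherent $\sO_\Gamma$-submodule $\sG$ of $\CC(\Gamma)$ is \emph{good} if it contains $\sO_\Gamma$, is equal to $\sO_\Gamma$ over $X \ssm B$, and satisfies $R^1p_*\sG = 0$.
\end{notation}

Since $X$ is normal and $B$ has codimension at least two, the first two conditions imply that $p_*\sG = \sO_X$.

\begin{lemma}\label{lem:good}
The structure sheaf $\sN$ of the normalisation of $\Gamma$ is good. Any kernel $\sK$ as in Proposition~\ref{prop:CM} is isomorphic to a good sheaf.
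\end{lemma}
\begin{proof}
Let $\mu: V \to \Gamma$ be a resolution, so that $\sN = \mu_*\sO_V$. By the Leray spectral sequence, $R^1p_*\sN$ embeds in $R^1(p\mu)_*\sO_V$, which vanishes because $X$ is smooth. The other two conditions are clear.

For the second statement, a generator of $p_*\sK \cong \sO_X$ is a global section of $\sK$. It generates $\sK$ over $X \ssm B$, where $p$ is an isomorphism. As $\sK$ is torsion-free of rank one, there is an embedding $\sK \to \CC(\Gamma)$ which sends this section to $1$.
\end{proof}

From now on we regard $\sK_0$ as a good sheaf. The choice of order is used in the following lemma.

\begin{lemma}\label{lem:nohom}
If $\sQ$ is a coherent sheaf on $\Gamma$ with $p_*\sQ = 0$, then $p_*\shHom(\sK_0,\sQ) = 0$.
\end{lemma}
\begin{proof}
Let $U \subseteq X$ be an affine open set, and work on $p^{-1}(U) \subseteq \Gamma$, where $H^1$ is right exact. Let $I$ be the image of a map $\sK_0 \to \sQ$. Then $H^0(I) = 0$ because $I \subseteq \sQ$, and $H^1(I) = 0$ because $I$ is a quotient of $\sK_0$.

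Let $x \in U$ have maximal ideal $\mathfrak m$. As $\mathfrak m I$ is a quotient of a finite direct sum of copies of $I$, we have $H^1(\mathfrak m I) = 0$. Hence the sheaf $I_x = I/\mathfrak m I$ on $Y$ has no global sections. If $I_x \neq 0$, then it is one-dimensional and $\chi(I_x) \leq 0$, so that $\cl(I_x) < 0$ by our choice of order. On the other hand, $I_x$ is a quotient of
\[ \sK_0/\mathfrak m \sK_0 = \sH^0(\Phi_{\phi,<}(\sO_x)), \]
so $\cl(I_x) \geq 0$ by Definition~\ref{def:P}(a). Thus $I_x = 0$ for all $x \in U$, and $I = 0$ by Nakayama's lemma.
\end{proof}

\begin{proposition}\label{prop:minimal}
\mbox{}
\begin{enumerate}
\item Every good sheaf contains $\sK_0$.
\item $\sK_0$ is a sheaf of $\sO_\Gamma$-subalgebras of $\sN$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) Let $\sG$ be good and put $\sQ = (\sK_0 + \sG)/\sG$. We have $p_*\sG = p_*(\sK_0 + \sG) = \sO_X$ and $R^1p_*\sG = 0$, so $p_*\sQ = 0$. By Lemma~\ref{lem:nohom}, the surjection $\sK_0 \to \sQ$ is zero.

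(2) By (1) and Lemma~\ref{lem:good}, $\sK_0 \subseteq \sN$. Put $\sQ = \sN/\sK_0$. As before, $p_*\sQ = 0$. Applying Lemma~\ref{lem:nohom} first to $\sQ$ and then to $\shHom(\sK_0,\sQ)$, we obtain
\[ \Hom(\sK_0 \otimes \sK_0, \sQ) = \Hom(\sK_0, \shHom(\sK_0,\sQ)) = 0. \]
In particular, the multiplication map $\sK_0 \otimes \sK_0 \to \sN$ has image in $\sK_0$.
\end{proof}

\subsection{The proof of the main theorem}
By Proposition~\ref{prop:minimal}(2), the relative spectrum $W = \Spec_\Gamma \sK_0$ is a partial normalisation of $\Gamma$.

\begin{theorem}\label{thm:W}
The variety $W$ is Cohen--Macaulay. For each of the following conditions, $W$ is the smallest partial normalisation $W'$ of $\Gamma$ which satisfies it:
\begin{enumerate}
\item $R^1p_*\sO_{W'} = 0$;
\item $R^1q_*\sO_{W'} = 0$;
\item the functor $\R q_* \Lder p^*: D(X) \to D(Y)$ defined by $W'$ is an equivalence.
\end{enumerate}
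\end{theorem}
\begin{proof}
By Proposition~\ref{prop:CM}, $W$ is Cohen--Macaulay and satisfies (1) and (2). By the projection formula, the functor defined by $W$ has kernel $\sK_0$, so $W$ also satisfies (3). It remains to prove minimality.

If $W'$ satisfies (1), then $\sO_{W'}$ is good, and so $\sO_W \subseteq \sO_{W'}$ by Proposition~\ref{prop:minimal}(1).

Applying what we have proved to $\phi^{-1}$ gives a partial normalisation $\widetilde W$ which satisfies both (1) and (2), and which is the smallest to satisfy (2). Each of $\sO_W$ and $\sO_{\widetilde W}$ is then contained in the other, so $W = \widetilde W$.

Finally, suppose that $W'$ satisfies (3). Then $\R q_*\sO_{W'}$ is the image of $\sO_X$ under an equivalence, so it is indecomposable. If $V \to W'$ is a resolution, the composite
\[ \sO_Y \to \R q_*\sO_{W'} \to \R q_*\sO_V \]
is an isomorphism. Thus $\sO_Y$ is a summand of $\R q_*\sO_{W'}$, and hence is all of it. So $W'$ satisfies (2), and $\sO_W \subseteq \sO_{W'}$.
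\end{proof}

\begin{remark}
Let $H$ be ample on $Y$. Suppose that $\phi$ is factored into flops whose contracted curves all have negative degree on the strict transform of $H$, as happens in the minimal model programme. The lexicographic order of Notation~\ref{not:K} then selects $\mathsf F$ at every step. So the composite of the Bridgeland--Chen functors along any such chain has kernel $\sO_W$.
\end{remark}

\subsection{Two examples}\label{EXAMPLES}
We compare $W$ with the two extreme partial normalisations of $\Gamma$.

\begin{example}
The variety $W$ need not be normal. Let $f_1, \dots, f_4$ be pairwise non-proportional linear forms in $z$ and $w$. Let $Z$ be a projective compactification of the hypersurface $xy = f_1f_2f_3f_4$ which is smooth away from the origin. Successively blowing up the closures of the divisors $x = f_i = 0$ gives a small resolution of $Z$. Let $X$ be obtained from the sequence $i = 1,2,3$ and $Y$ from the sequence $i = 4,3,2$.

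The graph $\Gamma$ is a closed subscheme of $X \times_Z Y$. The top direct image of $\sO_Y$ on $Z$ vanishes and commutes with base change, so $R^1p_*\sO_{X \times_Z Y} = 0$. Hence $R^1p_*\sO_\Gamma = 0$ and $W = \Gamma$. Now $X$ has a chart with coordinates $(s,z,w) \in \CC^\times \times \CC^2$ on which $x = sf_1f_2$, and $Y$ has a chart with coordinates $(t,z,w)$ on which $x = tf_3f_4$. Over these charts, $\Gamma$ is the irreducible hypersurface
\[ sf_1f_2 = tf_3f_4 \]
in $(\CC^\times)^2 \times \CC^2$. This is singular along the surface $z = w = 0$.
\end{example}

\begin{example}
Suppose that a fibre of $q: \Gamma \to Y$ contains a curve $C$ with $H^1(\sO_C) \neq 0$. Then $R^1q_*\sO_\Gamma \neq 0$ by right exactness. Thus $W \neq \Gamma$, and $\sO_\Gamma$ is not the kernel of an equivalence.

This occurs whenever $\phi$ is the Atiyah flop of a curve $C_1$, followed by the Atiyah flop of the strict transform of a curve $C_2$ which meets $C_1$ in two points. Indeed, let $C_1', C_2' \subseteq Y$ be the curves created by the two flops. They intersect, and $\Gamma$ contains $C_1 \times C_1'$ and $C_2 \times C_2'$. The fibre over a point of $C_1' \cap C_2'$ therefore contains the cycle $C_1 \cup C_2$.
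\end{example}

\section{Entropy}\label{ENTROPY}

In this section $\phi: X \dto X$ is a crepant birational automorphism. As $\phi$ is an isomorphism in codimension one, its dynamical degrees $\lambda_1(\phi)$ and $\lambda_2(\phi) = \lambda_1(\phi^{-1})$ are the spectral radii of $\phi_*$ on $N_1(X)$ and on $N^1(X)$, respectively. We let $\lambda(\phi) \geq 1$ be the larger of the two.

\subsection{Definitions and basic results}
Fix a very ample line bundle $L$ such that $L \otimes \omega_X^{-1}$ is ample, and let $G = L \oplus L^2 \oplus L^3 \oplus L^4$. Both $G$ and $G^\vee$ generate $D(X)$ under shifts, cones and summands \cite[Theorem~4]{Orl}. For $E, F \in D(X)$ and an autoequivalence $\Psi$, put
\[ e(E,F) = \sum_i \dim \Ext^i(E,F), \qquad e(\Psi) = e(G^\vee, \Psi G). \]
By \cite[Section~2]{DHKK}, the categorical entropy of $\Psi$, at parameter zero, is
\[ h(\Psi) = \lim_{n \to \infty} \tfrac1n \log e(\Psi^n). \]
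Let $\rho(\Psi)$ be the spectral radius of $\Psi$ on the numerical Grothendieck group of $X$. The following bounds are standard, but we include the short proof.

\begin{lemma}\label{lem:bounds}
{\rm (cf.~\cite{DHKK,KST})}
There is a constant $c > 0$ such that $\log \rho(\Psi) \leq h(\Psi) \leq \log(c\, e(\Psi))$ for all autoequivalences $\Psi$.
\end{lemma}
\begin{proof}
The structure sheaf of the diagonal is built from the generator $G \boxtimes G$ of $D(X \times X)$ in finitely many steps. So there is a constant $c$ with
\[ e(E,F) \leq c\, e(E,G)\, e(G^\vee,F) \]
for all $E$ and $F$. Taking $E = \Psi^{-1}(G^\vee)$ and $F = \Psi' G$ gives $e(\Psi\Psi') \leq c\, e(\Psi)\, e(\Psi')$, and hence the upper bound. Applying the displayed inequality twice shows that $|\chi(E,\Psi^n F)|$ is at most a constant multiple of $e(\Psi^n)$, where the constant depends only on $E$ and $F$. The lower bound follows, since $\chi$ is nondegenerate on the numerical Grothendieck group.
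\end{proof}

\subsection{Bounding cohomology}
To use Lemma~\ref{lem:bounds}, we must bound $e(\Phi_{\phi,<})$ by Euler characteristics. For a sheaf $\sG$ on $\Gamma$, write $\sG(a,b) = \sG \otimes p^*L^a \otimes q^*L^b$. Then
\[ \Ext^i(L^{-b}, \Phi_\sG(L^a)) = H^i(\sG(a,b)). \]

\begin{lemma}\label{lem:acyclic}
Let $\sQ$ be a coherent sheaf on $\Gamma$ with $\R p_*\sQ = \R q_*\sQ = 0$. Then $H^i(\sQ(a,b)) = 0$ for all $i > 0$ and $a,b \geq 0$.
\end{lemma}
\begin{proof}
The sheaf $\sQ(a,0)$ is a quotient of a direct sum of copies of $\sQ$, so $R^1q_*\sQ(a,0) = 0$. Thus $F = \R q_*\sQ(a,0)$ is a sheaf, and it is supported on $B'$. It has no cohomology, because $\R p_*\sQ(a,0) = \R p_*\sQ \otimes L^a = 0$. Now $F \otimes L^b$ is a quotient of a direct sum of copies of $F$, and $\dim B' \leq 1$. Hence $H^i(\sQ(a,b)) = H^i(F \otimes L^b) = 0$ for $i > 0$.
\end{proof}

\begin{proposition}\label{prop:euler}
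Let $\prec$ be an order for which all nonzero effective curve classes on $X$ are negative. Then for every order $<$ and every $\phi$,
\[ e(\Phi_{\phi,<}) \leq 2\chi(G^\vee, \Phi_{\phi,\prec}\,G) - \chi(G^\vee, \Phi_{\phi,<}\,G). \]
\end{proposition}
\begin{proof}
Let $\sK$ and $\Omega$ be the kernels of $\Phi_{\phi,<}$ and $\Phi_{\phi,\prec}$. The inverse of $\Phi_{\phi,\prec}$ is the lift of $\phi^{-1}$ considered in Notation~\ref{not:K}, so it has kernel $\sO_W$ by Theorem~\ref{thm:W}. By \eqref{dagger} and Grothendieck duality,
\[ \Omega \cong \sO_W^\dagger \cong \omega_W \otimes p^*\omega_X^{-1}. \]

We claim that $\Omega$ contains both $\sK$ and a sheaf to which a vanishing theorem applies. The object $\sK^\dagger$ is the kernel of $\Phi_{\phi^{-1},\phi_*<}$. By Proposition~\ref{prop:CM} it is torsion-free of rank one on $\Gamma$ with $\R p_*\sK^\dagger \cong \sO_X$, and so it is good by the proof of Lemma~\ref{lem:good}. Thus $\sO_W \subseteq \sK^\dagger$ by Proposition~\ref{prop:minimal}. Dualising gives a map $\sK \to \Omega$.

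Next, let $\mu: V \to W$ be a resolution and put $\sM = \mu_*\omega_V \otimes p^*\omega_X^{-1}$. The trace gives a map $\sM \to \Omega$. By Grauert--Riemenschneider vanishing, $\R\mu_*\omega_V = \mu_*\omega_V$, and so $\R p_*\sM \cong \sO_X$. As $\phi$ is crepant, we also have $\R q_*\sM \cong \sO_X$.

The maps $\sK \to \Omega$ and $\sM \to \Omega$ are isomorphisms away from $B \times B'$. They are injective, since $\sK$ and $\sM$ are torsion-free. After applying $\R p_*$ or $\R q_*$, each becomes a nonzero endomorphism of $\sO_X$, which is an isomorphism. So Lemma~\ref{lem:acyclic} applies to $\Omega/\sK$ and to $\Omega/\sM$.

Let $a,b \geq 1$. By Kawamata--Viehweg vanishing on $V$, the sheaf $\sM(a,b)$ has no higher cohomology. Hence neither does $\Omega(a,b)$. The long exact sequence for $\sK \subseteq \Omega$ now gives
\[ \sum_i h^i(\sK(a,b)) \leq \chi(\Omega(a,b)) + \chi((\Omega/\sK)(a,b)) = 2\chi(\Omega(a,b)) - \chi(\sK(a,b)). \]
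Summing over $1 \leq a,b \leq 4$ gives the result.
\end{proof}

\subsection{The entropy of a lift}
We now prove Theorem~\ref{ithm:main3}.

\begin{theorem}\label{thm:entropy}
Let $\phi$ be a crepant birational automorphism of $X$, and let $<$ be an order on $X$.
\begin{enumerate}
\item Every lift $\Psi$ of $\phi$ satisfies $h(\Psi) \geq \log\lambda(\phi)$.
\item $\lim_{n \to \infty} \frac1n h(\Phi_{\phi^n,<}) = \log\lambda(\phi)$.
\item If $\phi_*$ preserves $<$, then $h(\Phi_{\phi,<}) = \log\lambda(\phi)$.
\end{enumerate}
\end{theorem}
\begin{proof}
Write $\lambda = \lambda(\phi)$. The Chern character identifies the rational numerical Grothendieck group with
\[ \QQ \oplus N^1(X)_\QQ \oplus N_1(X)_\QQ \oplus \QQ. \]
By Lemma~\ref{lem:lift}, any lift $\Psi$ of $\phi$ acts by a block triangular matrix with diagonal blocks $1, \phi_*, \phi_*, 1$. So $\rho(\Psi) = \lambda$, and (1) follows from Lemma~\ref{lem:bounds}.

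Fix a factorisation of $\phi$ involving $r$ flops. By Theorem~\ref{thm:functor}(2), there are at most $2^r$ functors of the form $\Phi_{\phi,<'}$ as $<'$ ranges over all orders. Let $\varepsilon > 0$. Choose norms on the four summands for which the diagonal blocks have operator norm less than $\lambda + \varepsilon$. Rescaling these norms makes the finitely many off-diagonal blocks as small as we wish. We may therefore assume that every $\Phi_{\phi,<'}$ has operator norm at most $\lambda + \varepsilon$.

By Theorem~\ref{thm:functor}(4), both $\Phi_{\phi^n,<}$ and $\Phi_{\phi^n,\prec}$ are composites of $n$ such functors. Applying Proposition~\ref{prop:euler} to $\phi^n$, we obtain a constant $c_\varepsilon$ such that
\[ e(\Phi_{\phi^n,<}) \leq c_\varepsilon(\lambda + \varepsilon)^n \]
for all $n \geq 1$. By (1) and Lemma~\ref{lem:bounds},
\[ n\log\lambda \leq h(\Phi_{\phi^n,<}) \leq \log(c\,c_\varepsilon) + n\log(\lambda + \varepsilon), \]
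which proves (2). If $\phi_*$ preserves $<$, then $\Phi_{\phi^n,<} \cong \Phi_{\phi,<}^n$. Since $h(\Psi^n) = n\,h(\Psi)$, part (3) follows from (2).
\end{proof}

\begin{remark}
An invariant order exists if every irreducible factor over $\QQ$ of the characteristic polynomial of $\phi_*$ on $N_1(X)$ has a positive real root. Indeed, each composition factor of $N_1(X)_\QQ$ then embeds in $\mathbb R$ so that $\phi_*$ acts by a positive scalar, and we may combine the resulting orders lexicographically. This applies when all the eigenvalues of $\phi_*$ are $1$. It also applies when the characteristic polynomial is irreducible, because $\phi_*$ preserves the pseudo-effective cone of divisors and so has a positive real eigenvalue. When there is no invariant order, we do not know whether $\phi$ itself has a lift of entropy exactly $\log\lambda(\phi)$.
\end{remark}

\end{document}
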